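# Rational singularities and Kodaira dimension of moduli spaces of sheaves on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on any smooth complex projective surface, the moduli space of semistable sheaves of fixed rank and determinant has rational singularities when $c_2$ is large. We deduce that if the surface is minimal of general type, then the moduli space is of general type. There is no condition on the rank, the geometric genus, the canonical curves or the parity of the dimension.

## 1. Introduction

Let $X$ be a smooth connected complex projective surface with canonical class $K$. Fix a polarization $H$, which we may take very ample. Let $M=M_H(r,L,c_2)$ be the moduli space of Gieseker semistable sheaves of rank $r\ge2$, determinant $L$ and second Chern class $c_2$. Put $\Delta=2rc_2-(r-1)c_1^2$.

### Previous results

By work of Donaldson, Friedman, Zuo, Gieseker–Li and O'Grady, for $c_2\gg0$ the space $M$ is irreducible and normal of dimension $\Delta-(r^2-1)\chi(\mathcal O_X)$, and its stable locus is a local complete intersection (lci) [GL, O1, HL]. The next questions are how singular $M$ is, and whether it is of general type when $X$ is.

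Jun Li [Li] proved that $M$ is of general type for $c_2\gg0$ when $X$ is minimal of general type, $r=2$, $\dim M$ is even, and $X$ has a suitable reduced canonical curve. O'Grady [O2] extended the method to higher rank, subject to a conjecture on theta characteristics that he verified for special degrees. The method avoids the singularities of $M$ by using a generically nondegenerate holomorphic two-form. Brussee [Br2] computed the generic rank of this form for $r=2$ on regular surfaces of general type with $p_g>0$, with no condition on the canonical curves. The method cannot apply when $p_g=0$ or $\dim M$ is odd.

Yamada proved that the stable locus has canonical singularities for Enriques and bielliptic surfaces under numerical hypotheses [Y1], and in rank two for certain elliptic surfaces [Y2]. She uses the quadratic part of the Kuranishi equations. She also found, for every large $c_2$, stable bundles where that part has rank one and so decides nothing. Her survey [Y3] lists the Kodaira dimension, the canonicity of the singularities, and the control of the higher order terms as open problems.

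### New results

For lci varieties, $k$-rational singularities [CDM] form a hierarchy of conditions that grow stronger with $k$. The case $k=0$ is that of rational singularities, which for an lci is the same as canonical.

**Theorem A.** *Fix $X,H,r,c_1$, a real number $B$ and an integer $k\ge0$. There is $n_0$ with the following property. Let $E$ be torsion-free of rank $r$ with first Chern class $c_1$, $\mu_{\max}(E)\le B$ and $c_2(E)\ge n_0$. Then at $E$ the stack of coherent sheaves on $X$ is an lci of the expected dimension with $k$-rational singularities.*

**Theorem B.** *Fix $X,H,r,L,k$, and let $c_2\gg0$.*

1. *$M$ has rational singularities. Its stable locus has $k$-rational, hence canonical, singularities.*
2. *$M$ is Gorenstein with canonical singularities if all its points are stable, or $H$ lies on no wall, or $K$ is numerically a multiple of $H$.*
3. *In every case $M$ is birational to a connected component of $M_{H'}(r,L,c_2)$, for a nearby polarization $H'$, that is Gorenstein with canonical singularities.*

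**Theorem C.** *Let $X$ be of general type. Fix $H,r,L$, and let $c_2\gg0$.*

1. *If $X$ is minimal, then $M$ is of general type.*
2. *Let $\sigma:X\to X_{\min}$ be the map to the minimal model. If $L\in\sigma^*\mathrm{Pic}(X_{\min})+r\,\mathrm{Pic}(X)$, then $M$ is of general type. Otherwise $M$ is uniruled.*

In rank two, the condition in C(2) is $\mathrm{odd}(L)=0$ in the notation of [Br2]. In all three theorems the polarization is fixed before $c_2$ is taken large, and we do not make the bounds explicit.

### Method

Each traceless Higgs field $\varphi:E\to E\otimes K$ gives one Kuranishi equation at $E$, and the dimension of the space of such fields is bounded independently of $c_2$. If all nonzero $\varphi$ give equations with Hessian of large rank, the singularity is mild.

If one Hessian has small rank, we show that $E$ degenerates to $\bigoplus L_i\otimes I_{Z_i}$ with the line bundles $L_i$ in a bounded family (§5). At such a sheaf the quadratic terms may give no information. We instead bound the log canonical threshold of the critical locus from below, using explicit families in Hilbert schemes (§§3–4).

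## 2. A criterion for rational singularities

Fix $k$. Call a torsion-free sheaf $E$ *good* if at $E$ the stack of sheaves is an lci of dimension $p_g-\chi(E,E)$ with $k$-rational singularities. This is an open condition, and it can be tested on any smooth chart.

We use the following standard properties of the log canonical threshold of an ideal, or closed subscheme, on a smooth variety or complex manifold [Laz, Ch. 9], [Mu], [DK]. The unit ideal has threshold $\infty$ and the zero ideal has threshold $0$.

- **(L1)** The threshold increases with the ideal and is at most the codimension. We have $\mathrm{lct}(\mathfrak a^2)=\frac12\mathrm{lct}(\mathfrak a)$, and $\mathrm{lct}_y(\mathfrak a)\ge1/\mathrm{ord}_yf$ for $f\in\mathfrak a$.
- **(L2)** Pulling back along a morphism of smooth germs does not increase the threshold.
- **(L3)** The threshold of a sum of ideals in disjoint sets of variables is the sum of their thresholds. In particular $\dim Y-\mathrm{lct}_y(Y,Z)$ depends only on the germ $(Z,y)$.
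- **(L4)** In a holomorphic family, the threshold can only drop under specialization.

**Lemma 2.1.** *Let $f_1,\dots,f_c$ be functions on a smooth variety $Y$ vanishing at $z$. Put $g=\sum\lambda_if_i$ on $Y\times\mathbb A^c$, and let $J_g$ be the ideal of its partial derivatives. Suppose $\mathrm{lct}_{(z,\lambda)}(J_g)>2(c+k)$ for all $\lambda\ne0$. Then near $z$ the scheme $Z=V(f_1,\dots,f_c)$ has codimension $c$ and $k$-rational singularities.*

*Proof.* The ideal $J_g$ is homogeneous in $\lambda$. After shrinking $Y$, the inequality therefore holds on all of $U=Y\times(\mathbb A^c\setminus0)$. So $V(J_g)\cap U$ has dimension less than $\dim Y-c$. Its image in $Y$ is the locus in $Z$ where the $df_i$ are dependent. Every component of $Z$ has dimension at least $\dim Y-c$, so the $df_i$ are independent at its generic point. Thus $Z$ has codimension $c$.

The minimal exponent satisfies $\tilde\alpha(g|_U)\ge\mathrm{lct}_U\big((g)+J_g^2\big)$ by [CKM, Thm. 1.2]. Hence it exceeds $c+k$. By [CDMO, Thm. 1.1] it equals the minimal exponent $\tilde\alpha(Z)$. By [CDM, Thm. 1.1], the inequality $\tilde\alpha(Z)>c+k$ is equivalent to $k$-rationality. ∎

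A subscript $0$ denotes the traceless part. For $\varphi\in\mathrm{Hom}(E,E\otimes K)_0$, let $q_\varphi(\xi)=\mathrm{tr}(\varphi\circ\xi\circ\xi)$, a quadratic form on $\mathrm{Ext}^1(E,E)$. By Serre duality, its rank is that of
$$[\varphi,-]:\mathrm{Ext}^1(E,E)\to\mathrm{Ext}^1(E,E\otimes K).\tag{1}$$
For stable $E$ and $k=0$, case (a) below is Yamada's criterion [Y2].

**Proposition 2.2.** *Let $E$ be torsion-free and $c=\dim\mathrm{Hom}(E,E\otimes K)_0$. Then $E$ is good in each of the following cases.*

(a) *$\operatorname{rank}q_\varphi>2(c+k)$ for every $\varphi\neq0$.*

(b) *There are a vector bundle $F$, a smooth variety $S$, and a flat family of finite length quotients $F\to\mathcal T_s$ with kernels $E_s$, such that $E_{s_0}=E$ and the following holds. Put $V=H^0(\mathcal End_0F\otimes K)$. For $\varphi\in V$, let $\Sigma_\varphi\subset S$ be the closed subscheme on which the composite $E_s\to F\xrightarrow{\varphi}F\otimes K\to\mathcal T_s\otimes K$ vanishes. Then*
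$$\mathrm{lct}_{s_0}(S,\Sigma_\varphi)>2(\dim V+k)\quad\text{for every }\varphi\ne0.$$

*Proof.* Take $a\gg0$ and $\mathcal V=\mathcal O(-aH)^{\chi(E(aH))}$. Let $Q\subset\mathrm{Quot}(\mathcal V)$ be the usual smooth chart of the stack. It consists of the torsion-free quotients $E'$ with $H^{>0}(E'(aH))=0$ and $H^0(\mathcal V(aH))\cong H^0(E'(aH))$. Let $z\in Q$ represent $E$, and put $e=\dim T_zQ$.

By deformation theory, $\widehat{\mathcal O}_{Q,z}$ is cut out by $c$ power series in $e$ variables. Their quadratic parts are the forms $q_\varphi$, for $\varphi$ in a basis, pulled back along the surjection $T_zQ\to\mathrm{Ext}^1(E,E)$. See [Ar], [HL, §§2.A, 4.5].

We will use twice the following elementary fact: over a local ring, two generating systems of a finite module with the same cardinality differ by an invertible matrix.

Embed a neighbourhood of $z$ in a smooth $e$-dimensional variety $Y$. Its ideal has $c$ generators $f_1,\dots,f_c$. By the fact just quoted, for each $\lambda\neq0$ the quadratic part of $\sum\lambda_if_i$ is $q_\varphi$ for some $\varphi\ne0$.

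In case (a), the restriction of $J_g$ to $Y\times\{\lambda\}$ therefore contains more than $2(c+k)$ functions with independent differentials. By (L1)–(L3), Lemma 2.1 applies.

For (b), we first identify $V(J_g)$. Given a family $\mathcal E$ over a scheme $T$, with projection $\pi:X\times T\to T$, put
$$\mathrm{Ob}=\mathcal Ext^2_\pi(\mathcal E,\mathcal E)_0,\qquad \mathcal H_T=\operatorname{Spec}\operatorname{Sym}\mathrm{Ob}.$$
By relative duality, $\mathcal H_T$ represents traceless Higgs fields on pullbacks of $\mathcal E$. Its formation commutes with base change.

Let $\mathcal K$ be the universal kernel on $X\times Q$. Near $z$, represent $R\pi_*\mathcal Hom(\mathcal K,\mathcal E)$ by a minimal two-term free complex with differential $d$. Then $\operatorname{coker}d^\vee=\Omega_Q$ and $\operatorname{coker}d=\mathrm{Ob}\oplus\mathcal O_Q^{p_g}$. Splitting off the free summand gives $d:\mathcal O_Q^e\to\mathcal O_Q^c$ with $\operatorname{coker}d=\mathrm{Ob}$ and $\operatorname{coker}d^\vee=\Omega_Q$.

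The $df_i$ give another presentation of $\Omega_Q$ of the same size, so the two presentations are isomorphic near $z$. Hence $\mathrm{Ob}$ is the cokernel of the Jacobian matrix, and
$$\mathcal H_Q\cong\Big\{f_1=\dots=f_c=0,\ \sum\lambda_i\,df_i=0\Big\}=V(J_g).$$

Lift the family $E_s$ to a map of germs $(S,s_0)\to(Q,z)$. The pullback of $V(J_g)$ to $S\times\mathbb A^c$ is $\mathcal H_S$. After any base change, a Higgs field on $E_s$ extends uniquely to $F$, because the two sheaves agree outside a set of relative codimension two. So $\mathcal H_S$ is also a closed subscheme of $S\times V$, and its fibre over $\varphi$ is $\Sigma_\varphi$. In particular $c\le\dim V$.

Let $\lambda\ne0$ correspond to $\varphi\ne0$. Applying (L2), (L3) and (L2) again gives
$$\mathrm{lct}_{(z,\lambda)}(J_g)\ \ge\ \mathrm{lct}_{(s_0,\varphi)}(S\times V,\mathcal H_S)+c-\dim V\ \ge\ \mathrm{lct}_{s_0}(S,\Sigma_\varphi)+c-\dim V .$$
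The right side exceeds $2(c+k)$, so Lemma 2.1 applies. ∎

## 3. An estimate on the Hilbert scheme

Give $\mathbb A^2\times\mathbb A^q$ the coordinates $x,y,u_1,\dots,u_q$. Let $S_n$ parametrize its subschemes of length $n$ that project isomorphically onto a subscheme of $\mathbb A^2$. Such a subscheme is a pair $(Z,u)$ with $Z\in\mathrm{Hilb}^n(\mathbb A^2)$ and $u\in H^0(\mathcal O_Z)^q$. So $S_n$ is a vector bundle over $\mathrm{Hilb}^n(\mathbb A^2)$, and it is smooth by Fogarty's theorem.

For an ideal $\mathfrak c\subset\mathbb C\{x,y,u\}$, let $\Sigma(\mathfrak c)$ be the analytic subspace of $S_n$ that parametrizes subschemes on which $\mathfrak c$ vanishes. It is defined near any subscheme supported at the origin.

**Proposition 3.1.** *Let $\Phi\in\mathbb C\{x,y,u\}$ have order at most $m$, where $m\geq1$. Let $I,J\subset\mathbb C\{x,y\}$ be ideals, where $I$ has colength $n\ge1$ and $J$ has colength at most $n$. Let $\theta$ be the log canonical threshold of $\Sigma(\Phi J)\subset S_n$ at $(V(I),0)$. Then:*

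1. *$\theta\ge1/(m+n)$.*
2. *For every integer $N\ge1$ there is $n_1=n_1(m,N)$ such that $\theta\ge N$ whenever $n\ge n_1$.*

*Proof.* For (1), pull back to the family of translates of $(V(I),0)$, parametrized by $\mathbb A^{2+q}$. Since $x^n\in J$, the pulled back ideal contains $x^n\Phi$. Now use (L1) and (L2).

We prove (2) in three steps.

*Step 1: reduction to monomials.* Give the variables positive integer weights, with ratios close to $1$, such that distinct monomials of degree at most $\max(m,n)$ have distinct weights. The corresponding $\mathbb C^*$-action acts on $S_n$. It degenerates $\Phi$, after rescaling, to a monomial of degree at most $m$. It degenerates $I$ and $J$ flatly to monomial ideals. By (L4) we may therefore assume
$$\Phi=x^\alpha y^\beta u^\gamma,\qquad I=\bigoplus_{j\ge0}y^jx^{\rho_j}\mathbb C[x],\qquad J=\bigoplus_{j\ge0}y^jx^{\sigma_j}\mathbb C[x].$$
Here $\rho_j$ and $\sigma_j$ are the row lengths of the Young diagrams $\Lambda_I$ and $\Lambda_J$.

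*Step 2: for each $s\ge0$ there is $R(s)=R(s,m,N)$ such that $\theta\ge N$ if some row $b$ satisfies $\rho_b\ge R(s)$ and $\sigma_b\le\rho_b+s$.*

Put $\nu=mN$. For $1\le i\le\nu$ define
$$k_i=(m+1)^i,\qquad D=s+m+mk_\nu+1,\qquad d_i=iD,$$
and let $R(s)=\sum_id_i^2$. Introduce parameters $w_i$ and $t_{il}$, with $1\le l\le d_i$. Set
$$w(x)=\sum_iw_ix^{k_i},\qquad P(x)=x^{\rho_b-R(s)}\prod_{i,l}\big(x^{d_i}-t_{il}^{d_i}\big).$$
The roots $\xi_1,\dots,\xi_{\rho_b}$ of $P$ are linear forms in the $t_{il}$. Put $\xi_h=0$ for $h>\rho_b$, and let $P_j=\prod_{h\le\rho_j}(x-\xi_h)$. Then $P_b=P$ and $P_{j+1}$ divides $P_j$. Hence
$$I_t=\bigoplus_jy^jP_j\,\mathbb C[x]$$
is a flat family of ideals deforming $I$. It is a distraction in the sense of Hartshorne [Ha].

Embed $V(I_t)$ in $\mathbb A^{2+q}$ by
$$(x,y)\mapsto\big(x,\ y+w(x),\ w(x),\dots,w(x)\big).$$
This defines a map from the parameter space to $S_n$ sending $0$ to $(V(I),0)$. Let $\mathfrak a$ be the pullback of the ideal of $\Sigma(\Phi J)$.

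Since $x^{\sigma_b}y^b\in J$, modulo $\mathfrak a$ we have
$$x^{\alpha+\sigma_b}(y+w)^{\beta+b}w^{|\gamma|}\in I_t .$$
Taking the coefficient of $y^b$ shows that, modulo $\mathfrak a$, the polynomial $P$ divides $x^{\alpha+\sigma_b}w^{\beta+|\gamma|}$. It therefore divides $x^{\rho_b+s+m}w^m$. So $\mathfrak a$ contains the coefficient of every negative power of $x$ in the expansion at infinity of
$$\frac{x^{\rho_b+s+m}w^m}{P}=x^{s+m}w^m\prod_{i,l}\big(1-t_{il}^{d_i}x^{-d_i}\big)^{-1}.$$

Give $t_{il}$ weight $1/d_i$ and $w_i$ weight $0$. Put $z_i=\sum_lt_{il}^{d_i}$. Up to terms of weight at least $2$, the expansion is
$$x^{s+m}w^m\Big(1+\sum_iz_ix^{-iD}\Big).$$
The polynomial $x^{s+m}w^m$ has degree less than $D$. By uniqueness of expansions in base $m+1$, the coefficient of $x^{mk_i}$ in $w^m$ is $w_i^m$. Hence the coefficient of the negative power $x^{s+m+mk_i-iD}$ is
$$z_iw_i^m+(\text{terms of weight}\ge2).$$

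Each $z_i$ is a Fermat polynomial of degree $d_i$ in $d_i$ variables, so it has threshold $1$. Thus $z_iw_i^m$ has threshold $1/m$. These $\nu$ functions involve disjoint sets of variables. By (L2), (L4) and (L3),
$$\theta\ge\mathrm{lct}_0(\mathfrak a)\ge\mathrm{lct}_0(z_1w_1^m,\dots,z_\nu w_\nu^m)=\nu/m=N.$$
By symmetry, Step 2 also holds for columns.

*Step 3: a suitable row or column exists.* Put $R_0=R(0)$ and $n_1=R(R_0^2)^2$. Suppose some row or column of $\Lambda_I$ has length at least $R_0$ and is at least as long as the corresponding one of $\Lambda_J$. Then Step 2 applies with $s=0$.

Otherwise, every box of $\Lambda_I\setminus\Lambda_J$ lies in a row and in a column of $\Lambda_I$ of length less than $R_0$. Since $|\Lambda_J|\le|\Lambda_I|$, we get
$$|\Lambda_J\setminus\Lambda_I|\le|\Lambda_I\setminus\Lambda_J|\le R_0^2 .$$
The diagram $\Lambda_I$ has a row or column of length at least $\sqrt n\ge R(R_0^2)$. Step 2 applies to it with $s=R_0^2$. ∎

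## 4. Split sheaves

In §§4–5, *bounded* means bounded in terms of $X,H,r,c_1,B,k$, independently of $c_2$ and of the sheaf. A class in $\mathrm{NS}(X)$ is bounded if it lies in a finite set depending only on these data. We write $W(a)=W\otimes\mathcal O(aH)$.

Call a torsion-free sheaf *moderate* if its rank, $|\mu_{\max}|$ and $|\mu_{\min}|$ are bounded. The sheaves in Theorem A are moderate. We use the following standard facts [HL, Ch. 3].

- **(F1)** Duals, $\mathcal Hom$ sheaves, and tensor products modulo torsion of moderate sheaves are moderate. So are the kernel, the image, the saturated image, and the cokernel modulo torsion of a map between moderate sheaves.
- **(F2)** If $W$ is moderate, then $h^0(W)$ and $h^2(W)$ are bounded (Le Potier–Simpson).
- **(F3)** Moderate sheaves $W$ with $\chi(W)$ bounded below form a bounded family (Maruyama). So $W(a)$ is globally generated for a bounded $a$.
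- **(F4)** Effective divisors of bounded degree form a bounded family.

**Proposition 4.1.** *Let $E=\bigoplus_{i=1}^rL_i\otimes I_{Z_i}$, where the $c_1(L_i)$ are bounded and the $Z_i$ are finite. Then $E$ is good once $\ell=\sum\mathrm{length}(Z_i)$ exceeds a bounded constant.*

*Proof.* We apply Proposition 2.2(b) to $F=\bigoplus L_i$. By (F2) there is a bounded integer $N>2(\dim V+k)$.

Let $\varphi=(\varphi_{ij})\in V$. The entries $\varphi_{ij}$ and the differences $\varphi_{ii}-\varphi_{jj}$ are sections of line bundles of bounded degree. So there is a bounded $m$ such that those which are nonzero vanish to order at most $m-2$ at every point.

Fix $p\in\bigcup Z_i$. Choose analytic coordinates at $p$, and trivialize $K$ and the $L_i$ near $p$. Number the summands so that $Z_1$ has the largest length at $p$, and call this length $n_p$. For $(Z,u_2,\dots,u_r)\in S_{n_p}$ near $(Z_{1,p},0)$, replace $E$ near $p$ by
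$$\Big\{v\in\mathcal O^r:\ v_j\in I_{Z_j}\text{ for }j\ge2,\quad v_1+\sum_{i\ge2}u_iv_i=0\text{ on }Z\Big\}.$$
This is the kernel of a surjection onto $\mathcal O_Z\oplus\bigoplus_{j\ge2}\mathcal O_{Z_j}$, so the quotients form a flat family. Doing this independently at each $p$ gives a family over the smooth germ $S=\prod_pS_{n_p}$. The family is algebraic, since the coordinates serve only to identify a germ of $\mathrm{Hilb}(X)$ with one of $\mathrm{Hilb}(\mathbb A^2)$.

For $j\ge2$ and $h\in I_{Z_j,p}$, the vector $h(e_j-u_je_1)$ lies in the modified sheaf, where $u_j$ is lifted to a function near $p$. If $\varphi$ preserves that sheaf, then $h\Phi_j$ vanishes on $(Z,u)$, where
$$\Phi_j=\varphi_{1j}-u_j\varphi_{11}+\sum_{i\ge2}u_i(\varphi_{ij}-u_j\varphi_{i1}).$$
This holds over any base. Hence the ideal of $\Sigma_\varphi$ contains the ideal of $\Sigma(\Phi_jI_{Z_j,p})\subset S_{n_p}$.

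Regard the $\Phi_j$ as polynomials in $u$. Up to sign, their coefficients are all the off-diagonal entries of $\varphi$ and the differences $\varphi_{jj}-\varphi_{11}$. A nonzero traceless $\varphi$ is not scalar. So at each $p$ some $\Phi_j$ has order at most $m$.

By (L3), $\mathrm{lct}(S,\Sigma_\varphi)\ge\sum_p\theta_p$, with $\theta_p$ as in Proposition 3.1. If some $n_p\ge n_1(m,N)$, the sum is at least $N$. Otherwise there are at least $\ell/(rn_1)$ points $p$, and each contributes at least $1/(m+n_1)$. The sum is then at least $N$ once $\ell\ge Nrn_1(m+n_1)$. ∎

## 5. A Hessian of small rank forces a bounded flag

Call $W$ *tame* if it is moderate and, for a bounded $a$, the global sections of $W^{\vee\vee}(a)$ generate it at the generic point. Tameness passes to tensor products modulo torsion. It also passes to moderate targets of generically surjective maps.

**Lemma 5.1.** *Let $W$ be tame. Then $c_1(W)$ is bounded, $W^\vee$ is tame, and every moderate subsheaf of $W$ is tame. Moreover, $W$ has a full flag of saturated subsheaves with bounded first Chern classes.*

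*Proof.* We may assume $W$ is locally free, of rank $\rho$. Choose an injection $\mathcal O(-a)^\rho\to W$. Its determinant vanishes on an effective divisor $D$ of bounded degree. By (F4), $c_1(W)$ is bounded.

The transposed adjugate is an injection $\mathcal O(aH-D)^\rho\to W^\vee$. So $W^\vee$ is tame, again by (F4).

If $W'\subset W$ is moderate, then $W^\vee\to W'^\vee$ is generically surjective. So $W'^\vee$ is tame, and hence so is $W'$.

Finally, the saturations of the subsheaves $\mathcal O(-a)^j\subset W$ are moderate, hence tame. They form the required flag. ∎

**Lemma 5.2.** *Let $\psi:W\to W'$ be a map of moderate sheaves such that $H^1(\psi)$ has bounded rank. Then the saturation $I$ of its image is tame.*

*Proof.* Let $I_0=\operatorname{im}\psi$. The cokernel of $H^1(W)\to H^1(I_0)$ embeds in $H^2(\ker\psi)$. The kernel of $H^1(I)\to H^1(W')$ is a quotient of $H^0(W'/I)$. Both have bounded dimension by (F1) and (F2). So $H^1(I_0)\to H^1(I)$ has bounded rank.

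The torsion sheaf $T=I/I_0$ has $c_1(T)\cdot H$ bounded. Let $T'\subset T$ be the subsheaf generated by global sections, and let $I_1\subset I$ be its preimage. Since $H^0(T')=H^0(T)$, the maps from $H^1(I_0)$ to $H^1(I_1)$ and to $H^1(I)$ have the same kernel. Therefore
$$h^1(I_1)\le h^1(T')+O(1).$$

Filter $T'$ by adding one generating section at a time. The quotients are structure sheaves of proper subschemes $Y_j\subset X$. Their divisorial parts $D_j$ have bounded total degree, and $h^1(\mathcal O_{Y_j})=h^1(\mathcal O_{D_j})$. By (F4), $h^1(T')$ is bounded.

Thus the moderate sheaf $I_1$ has $\chi(I_1)$ bounded below. By (F3), $I_1(a)$ is globally generated for a bounded $a$. Since $I_1$ and $I$ agree generically, $I$ is tame. ∎

The next proof uses elementary modifications in the manner of Langton [Lt].

**Lemma 5.3.** *Let $U$ be a moderate vector bundle with $c_1(U)$ bounded. If $\mathcal End\,U$ is tame, then $U$ is tame.*

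*Proof.* Let $\rho=\operatorname{rk}U$, and let $\eta$ be the generic point of $X$. Choose $\psi_1,\dots,\psi_{\rho^2}:U\to U(a)$, with $a$ bounded, that form a basis at $\eta$. The resulting map $\mathcal O(-a)^{\rho^2}\to\mathcal End\,U$ has a determinant divisor $D\in|\rho^2aH|$. Its image contains $(\mathcal End\,U)(-D)$.

Call a rank $\rho$ locally free subsheaf $U'$ of the constant sheaf $U_\eta$ a *lattice* if $\psi_i(U')\subset U'(a)$ for all $i$. A lattice satisfies $(\mathcal End\,U)(-D)\cdot U'\subset U'$.

Over the local ring of a prime divisor, with uniformizer $t$, the nonzero finitely generated $\mathrm{End}\,U$-submodules of $U_\eta$ are the $t^jU$. Apply this to $(\mathcal End\,U)\cdot U'$. After twisting $U'$ by a divisor, we obtain
$$U(-D)\subset U'\subset U.\tag{2}$$

Lattices satisfying (2) are moderate and have bounded $c_1$. Twisting does not change $\mathcal End\,U'$. So by (F2), $\chi(\mathcal End\,U')$ is bounded above over all lattices. Choose a lattice $U'$ that maximizes it and satisfies (2). For any rank $\rho$ bundle $W$ with bounded $c_1$, Riemann–Roch gives
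$$\chi(\mathcal End\,W)=2\rho\,\chi(W)+O(1).\tag{3}$$

*Claim.* Let $C$ be an integral curve of bounded degree, with normalization $\nu:\tilde C\to C$. Then the Harder–Narasimhan slopes of $G=\nu^*U'$ are bounded.

Suppose two consecutive slopes differ by $\gamma>aH\cdot C$. Let $G_1\subset G$ be the corresponding term of the filtration, and put $G_2=G/G_1$. Then $\mathrm{Hom}(G_1,G_2(a))=0$, so every $\psi_i$ preserves $G_1$. Put
$$U''=\ker(U'\to\nu_*G_2).$$
This sheaf is locally free because $U'/U''$ is pure of dimension one. It is a lattice, and its first Chern class is bounded.

The degree of $G$ and the genus of $\tilde C$ are bounded. Hence
$$\chi(U'/U'')\le\chi(G_2)\le O(1)-\gamma/2 .$$
By (3), $\chi(\mathcal End\,U'')\ge\chi(\mathcal End\,U')+\rho\gamma-O(1)$. Maximality of $U'$ now bounds $\gamma$, which proves the claim.

Let $N$ be a line bundle of bounded degree on $C$. Serre duality on $C$ and the claim give
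$$h^1(C,\mathcal End\,U'\otimes N)\le h^0\big(\tilde C,\mathcal End\,G\otimes\nu^*(N^{-1}\otimes\omega_C)\big)=O(1).$$

The $\psi_i$ define an injection $\mathcal O(-a)^{\rho^2}\to\mathcal End\,U'$. Its cokernel is a quotient of $\mathcal End\,U'|_{D'}$ for some $D'\in|\rho^2aH|$. Filter $\mathcal O_{D'}$ by line bundles of bounded degree on its integral components. The last estimate then shows that the cokernel has bounded $h^1$.

So $\chi(\mathcal End\,U')$ is bounded below, and by (3) so is $\chi(U')$. By (F3), $U'$ is tame. By (2), so is $U$. ∎

**Proposition 5.4.** *Let $E$ be moderate with $c_1(E)$ bounded. Suppose $q_\varphi$ has bounded rank for some nonzero $\varphi\in\mathrm{Hom}(E,E\otimes K)_0$. Then $E$ has a full flag of saturated subsheaves with bounded first Chern classes.*

*Proof.* The groups $H^1(\mathcal End\,E)$ and $H^1(\mathcal End\,E\otimes K)$ embed in the two sides of (1). So the sheaf map
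$$[\varphi,-]:\mathcal End\,E\to\mathcal End\,E\otimes K$$
has bounded rank on $H^1$. Put $F=E^{\vee\vee}$ and trivialize $K$ at $\eta$. By Lemma 5.2, the saturated subsheaf $\mathcal I\subset\mathcal End\,F$ with generic fibre $[\varphi,\mathrm{End}\,F_\eta]$ is tame. It suffices to find a flag of $F$, since we can intersect it with $E$.

*Case 1: $\varphi$ is not nilpotent.* Being traceless, $\varphi$ has at least two distinct eigenvalues over the algebraic closure of $\mathbb C(X)$. The image of $[\varphi,-]$ contains all maps between distinct generalized eigenspaces. Hence
$$\mathcal I_\eta+\mathcal I_\eta\cdot\mathcal I_\eta=\mathrm{End}\,F_\eta,$$
and $\mathcal End\,F$ is tame. Lemmas 5.3 and 5.1 give the flag.

*Case 2: $\varphi$ is nilpotent.* Put $U_1=\ker(\varphi|_F)$ and $U_2=(F/U_1)^{\vee\vee}$. These are nonzero moderate bundles.

Under the trace form, $\mathcal I_\eta$ is the orthogonal complement of the centralizer of $\varphi$. The centralizer preserves $U_{1,\eta}$, so it is orthogonal to $\mathrm{Hom}(U_2,U_1)_\eta$. Thus $\mathcal Hom(U_2,U_1)\subset\mathcal I$. By Lemma 5.1, this sheaf and its dual are tame. In particular the class
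$$\operatorname{rk}(U_2)\,c_1(U_1)-\operatorname{rk}(U_1)\,c_1(U_2)$$
is bounded. Since $c_1(U_1)+c_1(U_2)=c_1(E)$, both $c_1(U_i)$ are bounded.

Composition maps $\mathcal Hom(U_2,U_1)\otimes\mathcal Hom(U_1,U_2)$ onto each $\mathcal End\,U_i$. So both $\mathcal End\,U_i$ are tame. Lemmas 5.3 and 5.1 give flags of $U_1$ and $U_2$, which combine to a flag of $F$. ∎

**Proof of Theorem A.** By (F2), $c=\dim\mathrm{Hom}(E,E\otimes K)_0$ is bounded. If every nonzero $\varphi$ has $\operatorname{rank}q_\varphi>2(c+k)$, then $E$ is good by Proposition 2.2(a).

Otherwise Proposition 5.4 gives a filtration of $E$ with $\operatorname{gr}E=\bigoplus L_i\otimes I_{Z_i}$ and all $c_1(L_i)$ bounded. Then
$$\sum\mathrm{length}(Z_i)=c_2(E)-\sum_{i<j}L_i\cdot L_j=c_2(E)+O(1).$$
So for $c_2(E)$ above a bounded constant, $\operatorname{gr}E$ is good by Proposition 4.1.

The Rees construction gives a flat family over $\mathbb A^1$ with special fibre $\operatorname{gr}E$ and all other fibres isomorphic to $E$. Goodness is open, so $E$ is good. ∎

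## 6. The coarse moduli space

We use the following theorem of O'Grady ([O1]; see [O2, Thms. 0.1 and 1.1]).

**(O)** *Fix a line bundle $N$. For $c_2\gg0$, $M$ is nonempty and irreducible. Its general point is a $\mu$-stable vector bundle $E$ with $H^0(\mathcal End_0E\otimes N)=0$.*

**Proposition 6.1.** *Let $H'$ be a polarization such that every $H'$-semistable sheaf with invariants $(r,L,c_2)$ is $\mu_H$-semistable. For $c_2$ above a bound independent of $H'$, the following hold.*

1. *$M_{H'}(r,L,c_2)$ has rational singularities. Its stable locus is an lci of the expected dimension with $k$-rational singularities.*
2. *Suppose that all Jordan–Hölder factors $E_j$ of these sheaves satisfy*
$$\frac{c_1(E_j)\cdot K}{\operatorname{rk}E_j}=\frac{L\cdot K}{r}.\tag{4}$$
*Let $M'$ be a connected component containing a stable point, and let $M'_0$ be its smooth stable locus. Then $M'\setminus M'_0$ has codimension at least two, and $M'$ is Gorenstein with canonical singularities.*

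*Proof.* (1) Write the moduli space as $R/\!\!/\mathrm{PGL}$, where $R$ is the semistable locus with determinant $L$ in a Quot scheme. Multiplication by $r$ is étale on $\mathrm{Pic}^0(X)$. So tensoring gives a smooth map from $R\times\mathrm{Pic}^0(X)$ to the stack of sheaves.

By Theorem A, $R$ is an lci of the expected dimension with $k$-rational singularities. Over the stable locus the quotient map is a principal bundle. By Boutot's theorem [Bo], good quotients by reductive groups preserve rational singularities. This proves (1).

(2) Let $E=\bigoplus E_j$ be polystable but not stable, with stable summands of ranks $r_j$. The Bogomolov inequality gives $\Delta(E_j)\ge0$. The Hodge index theorem gives $\sum\Delta(E_j)/r_j\le\Delta/r$. Each $E_j$ is moderate, so it varies in a moduli space of dimension at most $\Delta(E_j)+O(1)$.

The strictly semistable locus therefore has dimension at most $(1-1/r)\Delta+O(1)$, whereas $\dim M'=\Delta+O(1)$. Together with normality, this gives the codimension statement.

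Consider the linearized line bundle $\det R\pi_*R\mathcal Hom(\mathcal E,\mathcal E)$ on $R$. A point of a closed orbit represents a sheaf $E=\bigoplus V_j\otimes E_j$ with the $E_j$ stable and pairwise non-isomorphic. The group $\prod\mathrm{GL}(V_j)$ acts on the fibre there by the character
$$\prod_j\det(g_j)^{\chi(E,E_j)-\chi(E_j,E)}.$$
By Riemann–Roch the exponents are $\pm K\cdot(r\,c_1(E_j)-r_jL)$, and these vanish by (4). By Kempf's descent lemma [DN], the line bundle descends to $M'$.

On $M'_0$ we have $\mathrm{Hom}_0=\mathrm{Ext}^2_0=0$, so the descended line bundle is the canonical bundle there. Hence $K_{M'}$ is Cartier. Rational singularities with Cartier canonical divisor are Gorenstein and canonical [KM, Cor. 5.24]. ∎

**Proof of Theorem B.** We recall some facts from [HL, §4.C]. The walls are the hyperplanes $\xi^\perp$, for integral classes $\xi$ with $-r^2\Delta/4\le\xi^2<0$. They are locally finite in the ample cone. For a polarization on no wall, all Jordan–Hölder factors have $c_1(E_j)/r_j$ numerically equal to $L/r$.

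So (4) holds in each of the three cases of part (2). Parts (1) and (2) now follow from (O) and Proposition 6.1 with $H'=H$.

For part (3), take $H'$ in an open chamber whose closure contains $H$. For sheaves with our invariants,
$$\mu_H\text{-stable}\ \Rightarrow\ \mu_{H'}\text{-stable}\ \Rightarrow\ H'\text{-semistable}\ \Rightarrow\ \mu_H\text{-semistable}.$$
By (O), the $\mu_H$-stable locus is irreducible and dense in $M$. It is also open in a connected component $M'$ of $M_{H'}(r,L,c_2)$. Proposition 6.1 applies to this component. ∎

## 7. General type

**Lemma 7.1.** *Fix an effective divisor $D$. Fix a nonempty open condition on vector bundles on $D$ of rank $r$ and determinant $L|_D$. For $c_2\gg0$, the restriction to $D$ of a general $E\in M$ satisfies this condition.*

*Proof.* By (O) and Serre duality, $H^2(\mathcal End_0E(-D))=H^2(\mathcal End_0E)=0$. So $M$ is smooth at $E$, and $H^1(\mathcal End_0E)\to H^1(\mathcal End_0E|_D)$ is onto. The restriction map to the smooth stack of bundles on $D$ with determinant $L|_D$ is therefore open near $E$.

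That stack is irreducible. Indeed, for $j\gg0$ any two such bundles occur in the vector space of extensions of $L((r-1)j)|_D$ by $\mathcal O_D(-j)^{r-1}$. ∎

Now let $X$ be minimal of general type, and let $f:X\to X_{\rm can}$ contract the $(-2)$-curves. The next lemma is needed only when $K$ is not ample. Its proof combines a construction of Artin–Verdier [AV] with the elementary modification that realizes the spherical twist of Seidel and Thomas.

**Lemma 7.2.** *Let $Z$ be the scheme-theoretic fibre of $f$ over a singular point $p$. There is a bundle $G$ on $Z$ of rank $r$ and determinant $L|_Z$ with $H^1(\mathcal End\,G)=0$.*

*Proof.* We work on $X_p=X\times_{X_{\rm can}}\operatorname{Spec}\mathcal O_p$, and use the following facts about rational double points [A], [Lip].

- On $X_p$ we have $H^1(\mathcal O)=0$, and $H^2$ of every coherent sheaf vanishes.
- The exceptional curves $C_i$ are the simple roots of an ADE root system. The divisor $Z$ is the highest root, and $h^0(\mathcal O_Z)=\chi(\mathcal O_Z)=1$.
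- A line bundle with nonnegative degree on every $C_i$ is globally generated.

Call a line bundle $N$ on $X_p$ *admissible* if it is the determinant of a rank $r$ bundle $G$ on $X_p$ with $\mathrm{Ext}^1(G,G)=0$. Since $H^2$ vanishes, $H^1(\mathcal End\,G)$ then also vanishes on every closed subscheme. So it suffices to show that every $N$ is admissible.

*(i) $N$ is admissible if $N\cdot C_i\ge0$ for all $i$ and $N\cdot Z\le r$.*

If $N\cdot Z=0$, then $N$ is trivial and we take $G$ trivial. Otherwise a general section of $N$ identifies $N^{-1}|_Z$ with a proper ideal of $\mathcal O_Z$. So $h^0(N^{-1}|_Z)=0$ and $h^1(N^{-1}|_Z)=N\cdot Z-1$. By Nakayama's lemma, $H^1(X_p,N^{-1})$ is generated by $r-1$ elements. They define an extension
$$0\to\mathcal O^{r-1}\to G\to N\to0$$
with $H^1(G^\vee)=0$. The bundle $G$ is globally generated, so $\mathcal End\,G$ is a quotient of a sum of copies of $G^\vee$. Hence $H^1(\mathcal End\,G)=0$.

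*(ii) If $N$ is admissible and $C=C_i$, then $N(\pm rC)$ and $N((N\cdot C)C)$ are admissible.*

The first assertion follows by twisting $G$. For the second, $G|_C$ is rigid, so
$$G|_C=\mathcal O(j)^a\oplus\mathcal O(j+1)^{r-a},\qquad 1\le a\le r.$$
Put $T=\mathcal O_C(j)^a$ and $G'=\ker(G\to T)$. Then $\det G'=N(-aC)$, and $-a\equiv N\cdot C \pmod r$. It remains to show that $\mathrm{Ext}^1(G',G')=0$.

The bundle $G'|_C$ is an extension of $\mathcal O(j+1)^{r-a}$ by $\mathcal O(j+2)^a$. So $\mathrm{Hom}(G',T)=0$, and
$$\mathrm{Ext}^1(G',G')=\ker\big(\mathrm{Ext}^1(G',G)\to\mathrm{Ext}^1(G',T)\big).$$
The connecting map $\mathrm{Ext}^1(G',G)\to\mathrm{Ext}^2(T,G)$ is injective because $\mathrm{Ext}^1(G,G)=0$. The map $\mathrm{Ext}^2(T,G)\to\mathrm{Ext}^2(T,T)$ is injective because it is Serre dual to the bijection $\mathrm{Hom}(T,T)\to\mathrm{Hom}(G,T)$. Their composite factors through $\mathrm{Ext}^1(G',T)$. So the displayed kernel is zero.

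The operations in (ii) are invertible. On the degrees $(N\cdot C_i)$ they generate the affine Weyl group whose translation subgroup is $r$ times the root lattice. The inequalities in (i) define its fundamental alcove, which meets every orbit. Hence every $N$ is admissible. ∎

**Proof of Theorem C(1).** Let $M'$ be as in Theorem B(3). It is projective with canonical singularities and is birational to $M$. So it suffices to prove that $K_{M'}$ is big.

*A generically finite restriction map.* By Bombieri's theorem, $|mK|$ is base point free for $m\ge5$. Fix a smooth curve $C_0\in|5K|$. By Lemmas 7.1 and 7.2, for $c_2\gg0$ a general $E\in M$ has the following properties:

- $E$ is a $\mu_H$-stable bundle and defines a point of $M'_0$;
- $E|_{C_0}$ is stable;
- $H^1(Z,\mathcal End\,E|_Z)=0$ for every exceptional fibre $Z$ of $f$.

Fix such an $E$. The third property and Nakayama's lemma give $R^1f_*\mathcal End\,E=0$. The class $K$ is the pullback of the ample class $K_{X_{\rm can}}$. So for $m\gg0$, Serre duality and Serre vanishing give
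$$H^1\big(X,\mathcal End\,E(-mK)\big)^*=H^1\big(X_{\rm can},\,f_*\mathcal End\,E\otimes\omega_{X_{\rm can}}^{m+1}\big)=0.\tag{5}$$

The second property implies that $E$ is slope stable with respect to $K$. The Bogomolov–Langer restriction theorem [La, Thm. 5.2] allows a nef and big polarization. It shows that $E|_C$ is stable for smooth $C\in|mK|$ with $m\gg0$. Fix such a curve $C$.

Restriction defines a rational map
$$\mathrm{res}:M'\dashrightarrow SU_C$$
to the moduli space of semistable bundles on $C$ of rank $r$ and determinant $L|_C$. By (5), its differential at $E$ is injective. So $\mathrm{res}$ is generically finite onto its image.

*Theta functions.* Let $A$ be a bundle on $C$ with $\chi(E|_C\otimes A)=0$. The restriction to $C$ of a flat family of torsion-free sheaves is flat. So the line bundle
$$\Theta_A=\det R\pi_*(\mathcal E|_C\otimes A)^{-1}$$
and its canonical section $\theta_A$ are defined on all of $M'_0$. The line bundle depends only on the rank and determinant of $A$. Near $E$, both are pulled back from the corresponding objects on $SU_C$.

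On $SU_C$ the bundle $\Theta_A$ is ample [DN]. For a suitable rank $a$ and a fixed determinant, the sections $\theta_A$ have no common zero there [Fa], [LP]. They therefore define a finite map on $SU_C$, and hence a generically finite map on $M'_0$.

*The canonical class.* For a divisor $D$ on $X$, put
$$\delta(D)=\pi_*\big(\Delta(\mathcal E)\cdot D\big)\in\mathrm{Pic}(M'_0)_{\mathbb Q}.$$
The class $\Delta(\mathcal E)=-\mathrm{ch}_2\,R\mathcal Hom(\mathcal E,\mathcal E)$ exists even when a universal sheaf does not. Grothendieck–Riemann–Roch gives the standard formulas ([HL, §8.3], [O2, (1-12)])
$$K_{M'_0}=\tfrac12\,\delta(K),\qquad\Theta_A=\tfrac a{2r}\,\delta(C).$$
Thus $\Theta_A\sim_{\mathbb Q}\frac{am}{r}K_{M'_0}$. Since $M'$ is normal and $M'\setminus M'_0$ has codimension at least two, pluricanonical sections extend from $M'_0$ to $M'$. Hence $K_{M'}$ is big. ∎

**Proof of Theorem C(2).** We use the familiar description of moduli spaces on a blow-up (compare [Br1]). Let $\sigma_1:X\to X_1$ contract a $(-1)$-curve $C$. Let $C_0$ be a smooth very ample curve on $X_1$, of genus at least two, that misses $\sigma_1(C)$. Regard it also as a curve on $X$. By Lemma 7.1, a general $E\in M$ has $E|_{C_0}$ stable and $E|_C$ rigid.

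*Suppose $r$ divides $L\cdot C$.* After twisting by a multiple of $C$, we may assume $L=\sigma_1^*L_1$. Then $E|_C$ is trivial, so $E=\sigma_1^*E_1$ for a bundle $E_1$. This bundle is slope stable with respect to $C_0$.

Pullback identifies bundles on $X_1$ with an open substack of the bundles on $X$. So $M$ and the moduli space for $(X_1,C_0,r,L_1)$ with the same discriminant share a nonempty open set. By (O) they are birational.

*Suppose $r$ does not divide $L\cdot C$.* Then $E|_C=\mathcal O(j)^a\oplus\mathcal O(j+1)^{r-a}$ with $0<a<r$. The bundle $E'=\ker(E\to\mathcal O_C(j)^a)$ satisfies $E'|_C\cong\mathcal O(j+1)^r$. Moreover $E(-C)$ is the kernel of a quotient $E'\to\mathcal O_C(j+1)^{r-a}$. Varying this quotient gives a family of bundles through $E$, parametrized by a Grassmannian of positive dimension.

Its members are pairwise non-isomorphic. Indeed, an isomorphism between two of them restricts to an automorphism of $E$ on $X\setminus C$. This automorphism is scalar on the general member of $|C_0|$, so it is a constant scalar. The two quotients therefore coincide.

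So a rational variety of positive dimension passes through the general point of $M$, and $M$ is uniruled.

Induction on the number of blow-ups, together with part (1), completes the proof. ∎
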